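\documentclass[12pt]{article}
\usepackage{amsthm,enumerate,amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\one{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Global asymptotic stability for complex balanced chemical equations with diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider complex balanced mass action systems, such as those that are weakly reversible with deficiency zero, in which each species diffuses at its own positive rate in a bounded domain. We prove that every renormalized solution with all species initially present is bounded after a finite time and converges, uniformly in space and exponentially fast, to the positive equilibrium of its compatibility class. There is no restriction on the boundary equilibria, the order of the reactions, the ratios of the diffusion coefficients, or the space dimension. This proves the global attractor conjecture for reaction-diffusion systems. Earlier general results excluded either diffusion or boundary equilibria. The method also proves the conjecture for systems with constant time delays.
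\end{abstract}

\section{Introduction}

We study the long time behavior of chemical species $X_1,\dots,X_m$ that react and diffuse in a closed vessel. A reaction network is a finite set of {\em reactions} $y\to y'$ between {\em complexes} $y,y'\in\Z^m_{\ge0}$, the entries of a complex counting its molecules of each species. With mass action kinetics and rate constants $k_{y\to y'}>0$, a well mixed system obeys
\begin{equation}
\dot x=f(x):=\sum_{y\to y'}k_{y\to y'}\,x^y\,(y'-y),\qquad x^y=x_1^{y_1}\cdots x_m^{y_m}.
\label{eq:ode}
\end{equation}
The reaction vectors $y'-y$ span the {\em stoichiometric subspace} $S$, and a positive trajectory is confined to a {\em positive compatibility class} $(c+S)\cap\R^m_{>0}$.

If the system is complex balanced, each positive class contains exactly one equilibrium \cite{HJ}. The global attractor conjecture asserts that it attracts the whole class. The obstacle is that the Lyapunov function of Horn and Jackson is finite on the boundary of the class, where there may be other equilibria. Anderson \cite{And08} proved the conjecture for weakly reversible, deficiency zero systems under a discreteness condition on the boundary faces associated with semi-locking sets. Further cases were settled in \cite{And11,CNP,GMS,Pantea}. Craciun has given an argument for the general case \cite{Craciun}. In 2026 OpenAI proved persistence and permanence for all weakly reversible systems with fixed rates \cite{OAI1,OAI2}, which implies the conjecture for \eqref{eq:ode}; see \cite{LiuHuang} for an account.

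Now suppose that the vessel is not stirred. Let $\Omega\subset\R^N$ be a bounded, connected Lipschitz domain, scaled to have measure one, and let $d_1,\dots,d_m>0$. The concentrations satisfy
\begin{equation}
\partial_tu_i=d_i\Delta u_i+f_i(u)\ \text{ in }\Omega,\qquad \partial_\nu u_i=0\ \text{ on }\partial\Omega,\qquad u(0)=u^0.
\label{eq:pde}
\end{equation}
Equation \eqref{eq:ode} is the case of spatially constant data. Global boundedness of solutions to \eqref{eq:pde} is known only under restrictions, for example for quadratic reactions \cite{CGV,FMT}. For general complex balanced systems the available global solutions are the renormalized solutions of Fischer \cite{Fis15}.

Building on \cite{MHM,DFT}, Fellner and Tang \cite{FT} proved that renormalized solutions converge exponentially in $L^1$ {\em if there are no boundary equilibria}. They gave a conditional result in the presence of boundary equilibria and discussed a global attractor conjecture for \eqref{eq:pde}. It has been verified for particular networks \cite{DFT,FT,CJPT,CMT} and is described as open in \cite{AKT}. The results for \eqref{eq:ode} do not transfer directly. The convex invariant sets of \cite{OAI1,OAI2} need not be preserved by unequal diffusion, and the spatial averages of $u$ do not satisfy a closed equation.

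We will prove the conjecture in full (Theorem \ref{thm:main}). For every complex balanced system, and every renormalized solution with no species initially absent, there are $T,C,\lambda>0$ with
\[
\|u(t)-\bar x\|_{L^\infty(\Omega)}\le Ce^{-\lambda t}\qquad(t\ge T),
\]
where $\bar x$ is the positive equilibrium in the class of $\int_\Omega u^0$. We also determine exactly which species may be absent initially.

The proof rests on two new facts. The first is that renormalized solutions are eventually bounded, whatever the order of the reactions. We use De Giorgi iteration with truncated entropies, as in \cite{GV,CGV}. The growth restrictions of those papers are avoided by modifying the truncated entropy so that it agrees with the true entropy at very large concentrations. The second is a Harnack inequality for bounded solutions of an arbitrary mass action system. It shows that the spatial averages solve \eqref{eq:ode} with rate constants that vary in time between positive bounds. Reductions to variable rates go back to \cite{And11,CNP}, and the persistence result that we then need is obtained by the method of \cite{OAI1,OAI2}. We make no claim about regularity before time $T$, and the constants $T$ and $C$ depend on the solution.

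Section \ref{sec:prelim} collects preliminary results on networks, renormalized solutions, the heat semigroup, and variable rate constants. Section \ref{sec:main} proves the two facts above and deduces the main theorem. Section \ref{sec:ex} contains examples, and Section \ref{sec:delay} treats systems with time delays.

\section{Preliminary results}
\label{sec:prelim}

We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$, and set $\av v=\int_\Omega v$, $d_*=\min_id_i$ and $\one=(1,\dots,1)$. Derivatives in the concentrations are denoted by $D$ and $\partial_i$, and spatial gradients by $\nabla$. Logarithms and exponentials of vectors are taken entrywise. The constant $C$ may change from line to line. We fix a smooth nondecreasing function $\phi$ with $\phi=0$ on $(-\infty,1]$ and $\phi=1$ on $[2,\infty)$.

\subsection{Complex balanced systems}

\begin{definition}
A network is {\em weakly reversible} if every reaction lies on a directed cycle of reactions. Its {\em linkage classes} are the connected components of the reaction graph. Its {\em deficiency} is the number of complexes, minus the number of linkage classes, minus $\dim S$. A nonempty set $W$ of species is {\em semi-locking} if, whenever the product of a reaction contains a species of $W$, so does its source. The system is {\em complex balanced} at $c\in\R^m_{>0}$ if for every complex $z$
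\[
\sum_{y\to z}k_{y\to z}\,c^y=\sum_{z\to y'}k_{z\to y'}\,c^z .
\]
\end{definition}

\begin{theorem}[\cite{HJ,Horn,Feinberg}]
A weakly reversible system of deficiency zero is complex balanced for every choice of rate constants. A system that is complex balanced at $c$ is weakly reversible. Its positive equilibria are the points $\bar x$ with $\ln\bar x-\ln c\in S^\perp$, it is complex balanced at each of them, and each positive class contains exactly one.
\label{thm:HJ}
\end{theorem}

For a system that is complex balanced at $c$, define the entropy
\[
V(x)=V(x,c)=\sum_i\big(x_i\ln(x_i/c_i)-x_i+c_i\big).
\]
Let $x\in\R^m_{>0}$ and $v=\ln x-\ln c$. Complex balance gives $\sum k_{y\to y'}c^y(e^{y'\cdot v}-e^{y\cdot v})=0$, and therefore
\begin{equation}
-DV(x)\cdot f(x)=\sum_{y\to y'}k_{y\to y'}\,x^y\big(e^{(y'-y)\cdot v}-1-(y'-y)\cdot v\big)\ge0.
\label{eq:diss}
\end{equation}
Since $V$ is of order $|x|\ln|x|$ at infinity, we also have
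\begin{equation}
\sum_ix_i(\partial_iV)^2\le CV\ln V\qquad\text{where }V\ge2.
\label{eq:VlogV}
\end{equation}
Finally, for any network, a reaction that consumes $X_i$ has $X_i$ in its source. Hence on each bounded subset of $\R^m_{\ge0}$ there is a constant $B$ with
\begin{equation}
f_i(x)\ge-Bx_i.
\label{eq:qp}
\end{equation}

\subsection{Renormalized solutions}

In this subsection the system is complex balanced. Initial data are always nonnegative with $\av{V(u^0)}<\infty$.

\begin{definition}[\cite{Fis15}]
A nonnegative function $u$ is a {\em renormalized solution} of \eqref{eq:pde} if $u_i\in L^\infty_{loc}([0,\infty);L^1)$, $\sqrt{u_i}\in L^2_{loc}([0,\infty);H^1)$, and the following holds. For every smooth $\xi:\R^m_{\ge0}\to\R$ with $D\xi$ compactly supported, every $\psi\in C^\infty(\overline\Omega\times[0,\infty))$, and almost every $t$,
\begin{multline}
\av{\xi(u(t))\psi(t)}-\av{\xi(u^0)\psi(0)}\\
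=\int_0^t\!\!\int_\Omega\Big(\xi(u)\partial_t\psi-\sum_id_i\partial_i\xi(u)\nabla u_i\cdot\nabla\psi+\big(D\xi(u)\cdot f(u)-Q_\xi\big)\psi\Big).
\label{eq:ren}
\end{multline}
Here $Q_\xi=\sum_{i,j}d_i\,\partial_{ij}\xi(u)\,\nabla u_i\cdot\nabla u_j$ and $\nabla u_i=2\sqrt{u_i}\,\nabla\sqrt{u_i}$.
\end{definition}

Fischer \cite{Fis15} proved that such a solution exists for all these data, and that result needs only a locally Lipschitz $f$ satisfying \eqref{eq:diss} and \eqref{eq:qp}. Global weak solutions, and in particular global classical solutions, are renormalized \cite{Fis17}. Our results apply to every renormalized solution, so uniqueness is not needed. We put $\Gamma=\sum_i|\nabla\sqrt{u_i}|^2$.

The entropy inequality and the conservation laws for renormalized solutions are due to Fischer \cite{Fis17}. We need the inequality for modifications of $V$ as well, and we use a similar truncation.

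\begin{lemma}
Let $\Phi:\R^m_{\ge0}\to[0,\infty)$ be continuous, smooth on $\R^m_{>0}$, and equal to $V$ outside a bounded set, with $|\partial_i\Phi|\le C(1+|\ln x_i|)$ on bounded sets. Let $\gamma:[0,\infty)\to[0,1]$ be continuous, let $A\subset\R^m_{\ge0}$ be closed, and let $C_0\ge0$. Suppose that for all $x\in\R^m_{>0}$ and $p_1,\dots,p_m\in\R^N$,
\begin{equation}
\sum_{i,j}d_i\,\partial_{ij}\Phi(x)\,p_i\cdot p_j\ge\frac{d_*}2\sum_i\gamma(x_i)\frac{|p_i|^2}{x_i},\qquad D\Phi(x)\cdot f(x)\le C_01_A(x).
\label{eq:hyp}
\end{equation}
Then every renormalized solution satisfies, for all $0\le s<t$ outside a null subset of $(0,\infty)$,
\[
\av{\Phi(u(t))}+2d_*\sum_i\int_s^t\!\!\int_\Omega\gamma(u_i)|\nabla\sqrt{u_i}|^2\le\av{\Phi(u(s))}+C_0\int_s^t\!\!\int_\Omega1_A(u).
\]
\label{lem:chain}
\end{lemma}

\begin{proof}
For large $M$ let $\theta(r)=\int_0^r(1-\phi(\ln z/\ln M))\,dz$. Then $0\le\theta'\le1$, $\theta'=1$ on $[0,M]$, $\theta'=0$ on $[M^2,\infty)$, and $|\theta''(r)|\le C/(r\ln r)$ for $r\ge M$. Apply \eqref{eq:ren} with $\psi=1$ and $\xi=\theta(\Phi(\cdot+\delta\one))$, where $0<\delta<1$. Write $x=u+\delta\one$.

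Where $\theta''(\Phi(x))\ne0$ we have $\Phi=V$. Hence \eqref{eq:VlogV} and \eqref{eq:hyp} give
\[
Q_\xi\ge2d_*\,\theta'(\Phi(x))\sum_i\gamma(x_i)\frac{u_i}{x_i}|\nabla\sqrt{u_i}|^2-C\,1_{\{\Phi(x)\ge M\}}\Gamma,
\]
with $C$ independent of $M$ and $\delta$. The integral of the last term over $\Omega\times(s,t)$ tends to zero as $M\to\infty$, uniformly in $\delta$. On the support of $D\xi$ we have $|f(u)-f(x)|\le C_M\delta$, so
\[
D\xi(u)\cdot f(u)\le C_01_A(x)+C_M\,\delta(1+|\ln\delta|).
\]
Let $\delta\to0$ and then $M\to\infty$ along sequences. The result follows from Fatou's lemma, because $A$ is closed and $\nabla\sqrt{u_i}=0$ almost everywhere on $\{u_i=0\}$.
\end{proof}

\begin{lemma}
Every renormalized solution satisfies, for almost every $t$,
\begin{enumerate}[(i)]
\item $\av{V(u(t))}+2d_*\int_0^t\av\Gamma\le\av{V(u^0)}$;
\item $\av{u(t)}-\av{u^0}\in S$;
\item $|\{u_i(t)>0\}|\ge|\{u_i^0>0\}|$ for each $i$.
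\end{enumerate}
\label{lem:basic}
\end{lemma}

\begin{proof}
Part (i) is Lemma \ref{lem:chain} with $\Phi=V$, $\gamma=1$ and $C_0=0$.

For $w\in S^\perp$ the system is also complex balanced at $(c_ie^{-w_i})_i$. The corresponding entropy is $V(x)+w\cdot x$ plus a constant. By (i), $w\cdot(\av{u(t)}-\av{u^0})\le\av{V(u^0)}$ for all $w$ in a countable dense subset of $S^\perp$ and almost every $t$. A linear functional that is bounded above vanishes, which proves (ii).

For (iii), let $M\ge2$ and $L=\ln(1/\delta)\ge1$. Take $\psi=1$ and $\xi(x)=\chi(x)^2\ell(x_i)$, where
\[
\chi(x)=1-\phi\big(V(x+\delta\one)/M\big),\qquad\ell(r)=L^{-1}\ln(1+r/\delta).
\]
For fixed $M$ and small $\delta$ we have $0\le\ell\le2$ on the support of $\chi$. By \eqref{eq:qp}, $\chi^2\ell'f_i\ge-C_M/L$. By \eqref{eq:diss} at the point $x+\delta\one$, $D\chi\cdot f\ge-C_M\delta L$. Next, $\ell''=-L(\ell')^2$, so
\[
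Q_\xi=-d_iL\chi^2(\ell')^2|\nabla u_i|^2+2\chi\ell'\sum_j(d_i+d_j)\partial_j\chi\,\nabla u_i\cdot\nabla u_j+\ell\,Q_{\chi^2}.
\]
By \eqref{eq:VlogV}, both $(\sum_j|\partial_j\chi||\nabla u_j|)^2$ and $|Q_{\chi^2}|$ are at most $CM^{-1}(\ln M)\Gamma$. Young's inequality, applied to the middle term, gives $Q_\xi\le CM^{-1}(\ln M)\Gamma$. Thus
\[
\av{\xi(u(t))}\ge\av{\xi(u^0)}-\frac{C\ln M}M\int_0^t\av\Gamma-C_M\,t\,(L^{-1}+\delta L).
\]
As $\delta\to0$, $\ell(r)\to1_{\{r>0\}}$. Let $\delta\to0$ and then $M\to\infty$.
\end{proof}

\subsection{Bounded solutions}

Let $P^i_t=e^{td_i\Delta}$ be the Neumann heat semigroup. It preserves positivity, constants and averages, and is a contraction on every $L^p$. On a bounded Lipschitz domain,
\begin{equation}
\|P^i_tv\|_{p'}\le Ct^{-\frac N2(\frac1p-\frac1{p'})}\|v\|_p\qquad(0<t\le1,\ 1\le p\le p'\le\infty);
\label{eq:ultra}
\end{equation}
see \cite[Section 2.4]{Davies}. Together with the Poincar\'e inequality, this gives $\|P^i_tv-\av v\|_\infty\le Ce^{-t/C}\|v\|_1$ for $t\ge2$. We may therefore fix $\tau\ge1$ such that
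\begin{equation}
P^i_tv\ge\tfrac12\av v\qquad\text{for all }v\ge0,\ t\ge\tau\text{ and all }i.
\label{eq:lower}
\end{equation}

For any network, a {\em bounded solution} on $[T,\infty)$ is a nonnegative, essentially bounded function $u\in C([T,\infty);L^2)$ with
\[
u_i(t)=P^i_{t-s}u_i(s)+\int_s^tP^i_{t-r}f_i(u(r))\,dr\qquad(T\le s\le t).
\]
Suppose that a renormalized solution is essentially bounded on $\Omega\times(T,\infty)$. Choosing $\xi=x_i$ near its range shows that $u_i$ is a weak solution, in $L^2_{loc}([T,\infty);H^1)$, of a heat equation with bounded source. After modification at a null set of times, $u$ is thus a bounded solution.

\begin{lemma}
Let $B,T_1\ge1$ and $\mu\ge0$. Let $v_i\in C([0,T_1];L^2)$, for $i$ in some set $I$ of species, be bounded nonnegative functions with
\[
v_i(t)\le P^i_{t-s}v_i(s)+B\int_s^tP^i_{t-r}\Big(\mu+\sum_{j\in I}v_j(r)\Big)dr\qquad(0\le s\le t\le T_1).
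\]
Then $\|v_i(t)\|_\infty\le C(\mu+\sum_{j\in I}\|v_j(0)\|_1)$ for $1\le t\le T_1$, where $C$ does not depend on $\mu$ or $v$.
\label{lem:smooth}
\end{lemma}

\begin{proof}
Let $n_p(t)=\mu+\sum_j\|v_j(t)\|_p$. Gronwall's inequality gives $n_1(t)\le Cn_1(0)$. If $1/p-1/p'=1/N$, the factor in \eqref{eq:ultra} is $t^{-1/2}$, which is integrable. Taking $s=t-1/N$ gives $n_{p'}(t)\le C\sup_{[t-1/N,t]}n_p$. After $N$ such steps we have passed from $p=1$ to $p=\infty$.
\end{proof}

\subsection{Variable rate constants}

\begin{definition}[\cite{CNP}]
A network is {\em endotactic} if, for every $w\in\R^m$ and every reaction $y\to y'$ with $w\cdot(y'-y)>0$, there is a reaction $z\to z'$ with $w\cdot(z'-z)<0$ and $w\cdot z>w\cdot y$.
\end{definition}

Weakly reversible networks are endotactic: follow a path from $y'$ back to $y$, and take the first reaction along which the product with $w$ decreases.

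The next lemma is due to OpenAI \cite[Lemma 2.1 and Corollary 2.2]{OAI1}. We include a proof for completeness. The induction and the gluing are theirs, and we shorten the argument by working with sorted vectors.

\begin{lemma}
Let $E:[-1,1]^m\to(0,\infty)$ be any function. There are a finite nonempty set $F\subset[-1,1]^m$ and offsets $h_w=h_w(R)$, $w\in F$, with the following property for all large $R$. If $p\in[-1,1]^m$ and $w$ maximizes $w\cdot e^{Rp}-h_w$ over $F$, then $|p-w|_\infty<E(w)$.
\label{lem:affine}
\end{lemma}

\begin{proof}
Let $\Delta_m(b)=\{p:b\ge p_1\ge\dots\ge p_m\ge-1\}$. We prove the following claim by induction on $m$. For each $b\ge-1$ and each positive function $E$ on $\Delta_m(b)$, there are a finite set $F\subset\Delta_m(b)$ containing $b\one$, a number $\epsilon>0$, and offsets such that, for large $R$, we have $|h_w|\le e^{R(b-\epsilon)}$ and the conclusion of the lemma holds for all $p\in\Delta_m(b+\epsilon)$.

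The case $m=0$ is trivial. For $m\ge1$ and each $t\in[-1,b]$, apply the claim to $E(t,\cdot)$ on $\Delta_{m-1}(t)$, obtaining $F_t$, $\epsilon_t$ and $h^t$. Decrease $\epsilon_t$ so that $\epsilon_t<E(t,w')$ for all $w'\in F_t$. There is a chain $-1=t_0<\dots<t_l=b$ with $t_n-t_{n-1}<\epsilon_{t_n}+\epsilon_{t_{n-1}}$. Indeed, the supremum of the points reached by such chains is itself reached, and a chain ending before $b$ can be extended. Choose $s_n\in(t_{n-1},t_n)$ with $t_n-\epsilon_{t_n}<s_n<t_{n-1}+\epsilon_{t_{n-1}}$. Let $F$ consist of the vectors $(t_n,w')$, $w'\in F_{t_n}$, with offsets
\[
h^{t_n}_{w'}+H_n,\qquad H_n=\sum_{j=1}^n(t_j-t_{j-1})e^{Rs_j}.
\]
These satisfy the required bound if $\epsilon\le\epsilon_b$ is small.

Let $x=e^{Rp}$, and let $\Psi_n$ be the largest value of $w\cdot x-h_w$ among the $w$ with first entry $t_n$. These $w$ have all entries at most $t_n$ and include $t_n\one$. Hence $|\Psi_n-t_n|x|_1+H_n|\le e^{R(t_n-\epsilon_{t_n})}$, and
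\[
\Psi_n-\Psi_{n-1}=(t_n-t_{n-1})\big(|x|_1-e^{Rs_n}\big)+o(e^{Rs_n})
\]
uniformly in $p$. So if $(t_n,w')$ is a maximizer, then $|x|_1\ge e^{Rs_n}/2$ unless $n=0$, and $|x|_1\le2e^{Rs_{n+1}}$ unless $n=l$. Since $e^{Rp_1}\le|x|_1\le me^{Rp_1}$ and $-1\le p_1\le b+\epsilon$, we get $|p_1-t_n|\le\epsilon_{t_n}$ for large $R$. The induction hypothesis now applies to $(p_2,\dots,p_m)$, and the claim follows.

To obtain the lemma, decrease $E$ so that it is invariant under permutations, and take $b=1$. Add to $F$ all permutations of its elements, with the same offsets. If $w$ is a maximizer at $p$, then $p_i>p_j$ implies $w_i\ge w_j$, since otherwise exchanging $w_i$ and $w_j$ would increase the value. A single permutation therefore sorts both $p$ and $w$, and the claim applies to the sorted pair.
\end{proof}

The following statement is the extended permanence conjecture of \cite{CNP}. For fixed rates and weakly reversible networks it is the permanence theorem of \cite{OAI2}, and persistence of bounded weakly reversible trajectories with variable rates is treated in \cite{Craciun}. The proof is that of \cite{OAI2}, changed only in the comparison of reaction rates.

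\begin{theorem}
Consider an endotactic network, a number $\kappa\ge1$, and a positive class $\mathcal P$. There is a compact set $\mathcal K\subset\mathcal P$ such that, for all measurable rates $k_{y\to y'}(t)\in[1/\kappa,\kappa]$, every solution of \eqref{eq:ode} starting in $\mathcal P$ is global and lies in $\mathcal K$ for all large $t$.
\label{thm:perm}
\end{theorem}

\begin{proof}
Let $Z$ consist of the coordinate vectors and the differences of complexes. Let $E(w)$ be the least of $1/2$ and the numbers $|w\cdot v|/(2|v|_1)$ with $v\in Z$ and $w\cdot v\ne0$. Apply Lemma \ref{lem:affine}, and set
\[
\Psi_R(x)=\max_{w\in F}(w\cdot x-h_w),\qquad\mathcal B_R=[e^{-R},e^R]^m.
\]
Call $w$ {\em active} at $x$ if it attains this maximum. Since $F$ is finite, there is $\eta\in(0,1)$ with the following property for large $R$. If $w$ is active at $x\in\mathcal B_R$, $v\in Z$, and $w\cdot v\ne0$, then $v\cdot\ln x$ has the sign of $w\cdot v$ and $|v\cdot\ln x|\ge\eta R$.

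Let $w$ be active at $x\in\mathcal B_R$. For each reaction with $w\cdot(y'-y)>0$ there is then a reaction with $w\cdot(z'-z)<0$ and $x^y\le e^{-\eta R}x^z$. For large $R$, the positive terms of $w\cdot\dot x$ thus add up to at most half the absolute value of the sum of the negative terms. Hence $w\cdot\dot x\le0$. If $w\notin S^\perp$ there is a negative term, so $w\cdot\dot x\le-\delta_R$ for some $\delta_R>0$. At almost every time, $\frac d{dt}\Psi_R(x(t))=w\cdot\dot x$ for each active $w$. So $\Psi_R$ does not increase while a solution is in $\mathcal B_R$.

If $|\ln x|_\infty<\eta R$, only $w=0$ can be active. Thus $0\in F$ and $\Psi_R\ge-h_0$. The compact set $\mathcal K_R=\{x\in\mathcal B_R:\Psi_R(x)=-h_0\}$ contains all such $x$, and it lies in $\mathcal B_{R/2}$ because $E(0)=1/2$. It follows that $\mathcal K_R$ is forward invariant.

Fix $c\in\mathcal P$ and a large $R_0$ with $c\in\mathcal K_R$ for all $R\ge R_0$. If $w\in S^\perp$ is active at $x\in\mathcal P\cap\mathcal B_R$, then $\Psi_R(x)=w\cdot c-h_w\le-h_0$, so $x\in\mathcal K_R$. Hence $\Psi_R$ decreases at rate at least $\delta_R$ on $(\mathcal P\cap\mathcal B_R)\setminus\mathcal K_R$, and a solution that stays in $\mathcal P\cap\mathcal B_R$ must enter $\mathcal K_R$. Any solution starts in $\mathcal K_R$ for some $R=2^nR_0$. It then stays in $\mathcal B_{R/2}$, enters $\mathcal K_{R/2}$, and so on. We take $\mathcal K=\mathcal K_{R_0}\cap\mathcal P$.
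\end{proof}

\section{Main results}
\label{sec:main}

\subsection{Eventual boundedness}

We need a function that vanishes on a large box, equals the entropy at infinity, and is dissipated by diffusion with unequal coefficients. The reactions can increase such a function only on a bounded set of concentrations, so their order plays no role.

\begin{lemma}
Let the system be complex balanced, and let $K\ge1$. There is a constant $C_0$ with the following property. Let $K\le\alpha<4K$, and let $\gamma:[0,\infty)\to[0,1]$ be smooth, with $\gamma=0$ on $[0,\alpha]$ and $\gamma=1$ on $[4K,\infty)$. Put
\[
g(s)=\int_0^s(s-r)\frac{\gamma(r)}r\,dr,\qquad G(x)=\sum_ig(x_i),\qquad A=\{x:|x|_\infty\ge\alpha\}.
\]
Then there is a function $\Phi$ with $G/2\le\Phi\le2G$ that satisfies the hypotheses of Lemma \ref{lem:chain} for these $\gamma$, $A$ and $C_0$.
\label{lem:Phi}
\end{lemma}

\begin{proof}
Fix a smooth nondecreasing function $\rho$ with $\rho=5K$ on $[0,4K]$ and $\rho(s)=s$ for $s\ge6K$. For a small $\epsilon>0$, define
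\[
\sigma(x)=\sum_j\rho(x_j),\qquad\zeta=\phi(\epsilon\ln\sigma),\qquad U=V-G,\qquad\Phi=G+\zeta^2U.
\]
Note that $\sigma$ is comparable to $1+|x|$, and that $\Phi=V$ where $\sigma\ge e^{2/\epsilon}$. Until $\epsilon$ is fixed, constants are independent of $\epsilon$, $\alpha$ and $\gamma$.

The derivative $\partial_jU=\ln(x_j/c_j)-g'(x_j)$ is constant for $x_j\ge4K$, and $0\le g'\le\ln4$ on $[0,4K]$. Hence
\[
|U|\le C\sigma,\qquad\sqrt{x_j}\,|\partial_jU|\le C\sqrt\sigma.
\]
Let $\iota_j=1_{\{x_j\ge4K\}}$. Since $\rho'$ vanishes on $[0,4K]$ and $\rho''$ is supported in $[4K,6K]$,
\[
\sqrt{x_j}\,|\partial_j\zeta|\le\frac{C\epsilon\,\iota_j}{\sqrt\sigma},\qquad\sqrt{x_ix_j}\,|\partial_{ij}\zeta|\le\frac{C\epsilon\,\iota_i\iota_j}\sigma.
\]
Put $a_i=\gamma(x_i)+\zeta^2(1-\gamma(x_i))$. Then $a_i\ge\gamma(x_i)\ge\iota_i$ and $a_i\ge\zeta^2$. We compute
\[
\partial_{ij}\Phi=\delta_{ij}\frac{a_i}{x_i}+2\zeta(\partial_i\zeta\,\partial_jU+\partial_j\zeta\,\partial_iU)+2U(\partial_i\zeta\,\partial_j\zeta+\zeta\,\partial_{ij}\zeta).
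\]
The preceding bounds give
\[
\big|\sqrt{x_ix_j}\,\partial_{ij}\Phi-\delta_{ij}a_i\big|\le C\epsilon(\zeta\iota_i+\zeta\iota_j+\iota_i\iota_j)\le3C\epsilon\sqrt{a_ia_j}.
\]
Therefore $\sum_{i,j}d_i\partial_{ij}\Phi\,p_i\cdot p_j\ge(d_*-C\epsilon)\sum_ia_i|p_i|^2/x_i$. For small $\epsilon$ this is the first inequality in \eqref{eq:hyp}.

Where $\zeta\ne0$ we have $\sigma\ge e^{1/\epsilon}$, so $G\ge C^{-1}\sigma\ln\sigma\ge2|U|$ if $\epsilon$ is small. Thus $G/2\le\Phi\le2G$ everywhere. Now fix $\epsilon$.

It remains to bound $D\Phi\cdot f$. Off $A$ the function $\Phi$ vanishes identically. Where $\sigma>e^{2/\epsilon}$ we have $D\Phi\cdot f\le0$ by \eqref{eq:diss}. On the remaining bounded set, $\partial_i\Phi=\zeta^2\ln x_i+O(1)$ uniformly in $\gamma$, and $f_i(x)\ln x_i$ is bounded above by \eqref{eq:qp}. This gives $C_0$, and also the required bound on $|\partial_i\Phi|$.
\end{proof}

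\begin{proposition}
Let $u$ be a renormalized solution of a complex balanced system, and let $K\ge1$ satisfy $\av{u_i(t)}\le K$ for all $i$ and almost all $t$. Then there is a time $T$ such that $u_i\le4K$ almost everywhere on $\Omega\times(T,\infty)$, for all $i$.
\label{prop:bounded}
\end{proposition}

Such a $K$ always exists, by Lemma \ref{lem:basic}(i).

\begin{proof}
Let $q=2+4/N$ and fix $t_0\ge0$. For $n\ge0$ define
\[
l_n=(2-2^{-n})\sqrt K,\qquad t_n=t_0+1-2^{-n},\qquad v_n=\big((\sqrt{u_i}-l_n)_+\big)_{i=1}^m,
\]
and $Y_n=\int_{t_n}^{t_0+2}\|v_n\|_q^q\,dt$. We will use the Gagliardo--Nirenberg inequality
\begin{equation}
\|v\|_q^q\le C\|v\|_2^{4/N}\|v\|_{H^1}^2.
\label{eq:GN}
\end{equation}
All constants below are independent of $n$ and $t_0$.

We have $\|v_0\|_2^2\le mK$. Since $\av{\sqrt{u_i}}\le\sqrt K$, the $i$th entry of $v_0$ is at most $|\sqrt{u_i}-\av{\sqrt{u_i}}|$. The Poincar\'e inequality gives $\|v_0\|_{H^1}^2\le C\av\Gamma$. By \eqref{eq:GN} and Lemma \ref{lem:basic}(i),
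\begin{equation}
Y_0\le C\int_{t_0}^{t_0+2}\av\Gamma\,dt\longrightarrow0\qquad\text{as }t_0\to\infty.
\label{eq:Y0}
\end{equation}

For $n\ge1$, apply Lemma \ref{lem:Phi} with $\sqrt\alpha=(l_{n-1}+l_n)/2$ and a function $\gamma$ equal to one on $[l_n^2,\infty)$. Call the resulting objects $\Phi_n$ and $A_n$. For $s\ge l_n^2$,
\[
(\sqrt s-l_n)^2\le s\ln(s/l_n^2)-s+l_n^2\le g(s).
\]
Hence $\Phi_n(u)\ge|v_n|^2/2$. Also $|\nabla v_n|^2\le\sum_i\gamma(u_i)|\nabla\sqrt{u_i}|^2$. In the other direction, $1+g(s)\le Cs^{q/2}$ for $s\ge1$, and $\sqrt s\le2^{n+2}(\sqrt s-l_{n-1})$ for $s\ge\alpha$. Applying this to the largest entry of $u$ gives
\[
\Phi_n(u)+1_{A_n}(u)\le C2^{qn}|v_{n-1}|^q.
\]

Now use Lemma \ref{lem:chain} with $s\in(t_{n-1},t_n)$ and $t\in(t_n,t_0+2)$, and average over $s$. The interval of averaging has length $2^{-n}$, so
\[
\operatorname*{ess\,sup}_{t_n<t<t_0+2}\|v_n(t)\|_2^2+\int_{t_n}^{t_0+2}\|\nabla v_n\|_2^2\,dt\le C2^{(q+1)n}Y_{n-1}.
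\]
By \eqref{eq:GN}, there is a constant $b>1$ such that $Y_n\le b^nY_{n-1}^{1+2/N}$ for all $n\ge1$. If $Y_0$ is small enough in terms of $b$ and $N$, induction gives $Y_n\le b^{-nN/2}Y_0$. By \eqref{eq:Y0} this happens for all large $t_0$. Then $Y_n\to0$, which means that $\sqrt{u_i}\le2\sqrt K$ almost everywhere on $\Omega\times(t_0+1,t_0+2)$.
\end{proof}

\subsection{A Harnack inequality}

The next result makes no assumption on the network. Its constant does not deteriorate when concentrations are small.

\begin{proposition}
For every mass action system and every $M>0$ there is a constant $C$ such that every bounded solution on $[T,\infty)$ with values in $[0,M]^m$ satisfies
\[
\operatorname*{ess\,sup}_\Omega u_i(t)\le C\operatorname*{ess\,inf}_\Omega u_i(t)\qquad(t\ge T+m\tau,\ 1\le i\le m).
\]
\label{prop:harnack}
\end{proposition}

\begin{proof}
After a translation in time, it suffices to consider a solution on $[0,m\tau]$ and the time $t=m\tau$. All constants will be independent of $u$. Say that a complex $y$ {\em feeds} $i$ if there is a reaction $y\to y'$ with $y_i'>y_i$. For some $B$ we have, on $[0,M]^m$,
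\[
-Bx_i+B^{-1}\sum_{y\text{ feeds }i}x^y\le f_i(x)\le B\sum_{y\text{ feeds }i}x^y.
\]
The left inequality yields
\begin{equation}
u_i(t)\ge e^{-B(t-s)}P^i_{t-s}u_i(s)+B^{-1}\sum_{y\text{ feeds }i}\int_s^te^{-B(t-r)}P^i_{t-r}\big(u(r)^y\big)\,dr.
\label{eq:duh}
\end{equation}

We show by induction on $n\le m$ that there are a set $J$ of $n$ species and numbers $\mu_j\ge0$ such that
\begin{equation}
C^{-1}\mu_j\le u_j(t)\le C\mu_j\qquad(j\in J,\ n\tau\le t\le m\tau).
\label{eq:ind}
\end{equation}
The case $n=0$ is vacuous, and the case $n=m$ is the proposition.

Assume \eqref{eq:ind} for some $n<m$, and let $I$ be the complement of $J$. Let $\mu$ be the largest of the following numbers:
\begin{enumerate}[(a)]
\item $\av{u_i(n\tau)}$, for $i\in I$;
\item $\prod_{j\in J}\mu_j^{y_j}$, for complexes $y$ supported in $J$ that feed some $i\in I$.
\end{enumerate}
An empty product is one. If $y$ is as in (b), then $u^y\le C\mu$ on $[n\tau,m\tau]$. If instead $y$ contains a species $j\in I$, then $u^y\le Cu_j$. Hence
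\[
f_i(u)\le C\Big(\mu+\sum_{j\in I}u_j\Big)\qquad(i\in I,\ n\tau\le t\le m\tau).
\]
Lemma \ref{lem:smooth} gives $u_i\le C\mu$ on $[(n+1)\tau,m\tau]$ for every $i\in I$.

Now let $i\in I$ be a species for which the value $\mu$ occurs in (a) or (b). Use \eqref{eq:duh} with $s=n\tau$ and $t\in[(n+1)\tau,m\tau]$. In case (a), the first term is at least $\mu/C$, by \eqref{eq:lower}. In case (b), we have $u^y\ge\mu/C$ by \eqref{eq:ind}, so the second term is bounded below by a positive multiple of $\mu$. Adding $i$ to $J$, with $\mu_i=\mu$, completes the induction.
\end{proof}

\begin{theorem}
Let the network be endotactic, for instance weakly reversible. Let $u$ be a bounded solution on $[T,\infty)$ with $\av{u(T)}\in\R^m_{>0}$. Then there is $\epsilon>0$ such that $u_i(t)\ge\epsilon$ almost everywhere in $\Omega$, for all $i$ and all large $t$.
\label{thm:persist}
\end{theorem}

\begin{proof}
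The average $a(t)=\av{u(t)}$ satisfies $\dot a=\av{f(u)}$. By \eqref{eq:qp}, $\dot a_i\ge-Ba_i$, so $a$ stays positive. We may therefore write
\[
\dot a=\sum_{y\to y'}\tilde k_{y\to y'}(t)\,a^y(y'-y),\qquad\tilde k_{y\to y'}(t)=k_{y\to y'}\frac{\av{u(t)^y}}{a(t)^y}.
\]
By Proposition \ref{prop:harnack}, $a_i/C\le u_i\le Ca_i$ for $t\ge T+m\tau$. The rates $\tilde k$ then lie between positive constants. Theorem \ref{thm:perm} bounds $a$ from below, and hence $u$ as well.
\end{proof}

\subsection{Global stability}

\begin{theorem}
Consider a complex balanced mass action system on a bounded, connected Lipschitz domain $\Omega\subset\R^N$, with any positive diffusion coefficients. Let $u$ be a renormalized solution of \eqref{eq:pde}, and let $W_0$ be the set of species with $u_i^0=0$ almost everywhere. Then there are an equilibrium $\bar x\in(\av{u^0}+S)\cap\R^m_{\ge0}$ of \eqref{eq:ode} and constants $T,C,\lambda>0$ such that $u$ is a bounded solution on $[T,\infty)$ and
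\begin{equation}
\|u(t)-\bar x\|_\infty\le Ce^{-\lambda t}\qquad(t\ge T).
\label{eq:conv}
\end{equation}
The set of species that vanish at $\bar x$ is either empty or a semi-locking subset of $W_0$. In particular, if $W_0$ contains no semi-locking set, as when all species are initially present, then $\bar x$ is the unique positive equilibrium in $\av{u^0}+S$.
\label{thm:main}
\end{theorem}

\begin{proof}
By Proposition \ref{prop:bounded}, $u$ is a bounded solution on some interval $[T,\infty)$. We will increase $T$ when needed. Let $a=\av u$, and let $W$ be the set of species whose average vanishes for all $t\ge T$. By Lemma \ref{lem:basic}, $a(t)\in\av{u^0}+S$ and $W\subset W_0$. An average that is once positive stays positive, by \eqref{eq:qp}. So by Proposition \ref{prop:harnack} we may assume that $u_i(t)>0$ almost everywhere, for all $X_i\notin W$ and $t\ge T$.

Suppose that $W\ne\emptyset$, and call a complex {\em free} if it contains no species of $W$. If a reaction had a free source and a product containing $X_i\in W$, then $f_i(u)$ would have a positive term and no negative term. This would give $\dot a_i>0$, a contradiction. Thus $W$ is semi-locking. By weak reversibility, the free complexes form a union of linkage classes, and all other reactions have rate zero. The species outside $W$ therefore solve \eqref{eq:pde} for this subnetwork, which is again complex balanced. Its reaction vectors lie in $S$, and its equilibria, extended by zero, are equilibria of the whole system. If no species remain, then $u=0$ and we are done. It therefore suffices to prove \eqref{eq:conv}, with $\bar x$ positive, when $W=\emptyset$.

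In that case Theorem \ref{thm:persist} shows that, for $t\ge T$, the values of $u$ lie in a compact subset of $\R^m_{>0}$. From here we use the entropy method, as in \cite{DFT,FT}. Let $\bar x$ be the positive equilibrium in $a(T)+S$, and let $\Pi$ be the orthogonal projection onto $S$. Put $v=\ln u-\ln\bar x$ and $\mathcal E(t)=\av{V(u(t),\bar x)}$. Then $|v|$ is comparable to $|u-\bar x|$, and $\mathcal E$ is comparable to $\|u-\bar x\|_2^2$. By \eqref{eq:ren}, with $\xi=V(\cdot,\bar x)$ near the range of $u$, and by \eqref{eq:diss},
\[
-\mathcal E'\ge C^{-1}\big(\|\nabla u\|_2^2+\|\Pi v\|_2^2\big)
\]
for almost every $t\ge T$. Since $a-\bar x\in S$, the Poincar\'e inequality gives
\begin{align*}
C^{-1}\|u-\bar x\|_2^2\le\av{(u-\bar x)\cdot v}&=\av{(u-a)\cdot v}+\av{(a-\bar x)\cdot\Pi v}\\
&\le C\|u-\bar x\|_2\big(\|\nabla u\|_2+\|\Pi v\|_2\big).
\end{align*}
Hence $\mathcal E'\le-2\lambda\mathcal E$ for some $\lambda>0$, and $\|u(t)-\bar x\|_2\le Ce^{-\lambda t}$. Finally, $|f(u)|\le C|u-\bar x|$. Lemma \ref{lem:smooth}, applied to the functions $|u_i-\bar x_i|$ with $\mu=0$, gives
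\begin{equation}
\|u(t+1)-\bar x\|_\infty\le C\|u(t)-\bar x\|_2.
\label{eq:upgrade}
\end{equation}
This proves \eqref{eq:conv}.
\end{proof}

\begin{remark}
The condition on $W_0$ cannot be weakened. Suppose that $W_0$ contains a semi-locking set $W$. A renormalized solution for the subnetwork of free complexes, extended by zero, is a renormalized solution of \eqref{eq:pde} in which the species of $W$ never appear.
\end{remark}

\begin{corollary}
For a weakly reversible, deficiency zero network with any positive rate constants and diffusion coefficients, each positive equilibrium $\bar x$ is globally asymptotically stable for \eqref{eq:pde} in the following sense. If $\av{u^0}$ lies in the positive class of $\bar x$, then every renormalized solution satisfies \eqref{eq:conv}, and $\av{V(u(t),\bar x)}\le\av{V(u^0,\bar x)}$ for almost every $t$.
\end{corollary}

\begin{proof}
Combine Theorem \ref{thm:HJ}, Lemma \ref{lem:basic}(i), and Theorem \ref{thm:main}.
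\end{proof}

Boundary equilibria do not reduce the final rate of convergence either. Let $0=\nu_0<\nu_1\le\cdots$ be the Neumann eigenvalues of $-\Delta$, and let $\mathcal J=Df(\bar x)$. Let $-\lambda_*$ be the largest real part of an eigenvalue of $\mathcal J|_S$ or of $\mathcal J-\nu_n\operatorname{diag}(d_i)$, $n\ge1$. Thus $\lambda_*$ is the decay rate of the linearized equation.

\begin{corollary}
If $\bar x$ is positive, then \eqref{eq:conv} holds for every $\lambda<\lambda_*$.
\end{corollary}

\begin{proof}
Let $X=\{v\in L^2(\Omega;\R^m):\av v\in S\}$ and $\mathcal L=\operatorname{diag}(d_i)\Delta+\mathcal J$. Expanding in eigenfunctions shows that $\|e^{t\mathcal L}\|_{X\to X}\le C_\lambda e^{-\lambda t}$. The function $v=u-\bar x\in X$ solves $\partial_tv=\mathcal Lv+r$, where $r$ takes values in $S$ and $\|r\|_2\le C\|v\|_\infty\|v\|_2$. By Theorem \ref{thm:main}, $\|v\|_\infty$ is integrable on $[T,\infty)$. Gronwall's inequality gives $\|v\|_2\le Ce^{-\lambda t}$, and \eqref{eq:upgrade} completes the proof.
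\end{proof}

\section{Examples}
\label{sec:ex}

\begin{example}
The network
\[
2A\rightleftarrows A+B\rightleftarrows B+C
\]
is treated without diffusion in \cite{And08}. It is weakly reversible with deficiency zero, and its minimal semi-locking sets are $\{A,B\}$ and $\{A,C\}$. Each class is a triangle with two boundary equilibria, so the unconditional theorem of \cite{FT} does not apply. By Theorem \ref{thm:main}, every renormalized solution converges uniformly to the positive equilibrium, provided that $A$ is initially present or that both $B$ and $C$ are. The species may start in disjoint parts of the vessel.
\end{example}

\begin{example}
Consider
\[
3A+B\to2A+2C\to A+3D\to3A+B,\qquad2B+2C\rightleftarrows4D.
\]
There are five complexes and two linkage classes, and $S=\{v:\sum_iv_i=0\}$ has dimension three. The deficiency is therefore zero. The minimal semi-locking sets are $\{A\}$ and $\{B,C,D\}$. Each class contains a curve of boundary equilibria, on which $x_A=0$ and the reversible reaction is balanced. Thus the hypotheses of both \cite{And08} and \cite{FT} fail. The reactions have order four, so the bounds of \cite{CGV,FMT} for quadratic systems are not available. Nevertheless, in every dimension, every renormalized solution is eventually bounded. It converges to the positive equilibrium whenever $A$ and at least one other species are initially present.
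\end{example}

\section{Systems with time delays}
\label{sec:delay}

Lipt\'ak, Hangos, Pituk and Szederk\'enyi \cite{LHPS} studied well mixed systems in which each reaction releases its products after a delay. Index the reactions as $y_r\to y_r'$, with rate constants $k_r$ and delays $\tau_r\in[0,\bar\tau]$. The equation is
\begin{equation}
\dot x(t)=\sum_rk_r\big(x(t-\tau_r)^{y_r}y_r'-x(t)^{y_r}y_r\big).
\label{eq:delay}
\end{equation}
Including the material in transit gives the vector
\[
z(t)=x(t)+\sum_rk_r\Big(\int_{t-\tau_r}^tx(s)^{y_r}ds\Big)y_r,\qquad\dot z(t)=\sum_rk_r\,x(t-\tau_r)^{y_r}(y_r'-y_r),
\]
which remains in $z(0)+S$. For complex balanced systems, \cite{LHPS} proves local asymptotic stability relative to these classes and leaves global stability open. The argument of Proposition \ref{prop:harnack}, with time in place of space, settles the question.

\begin{theorem}
Let the system be complex balanced. Every solution of \eqref{eq:delay} with continuous positive initial data on $[-\bar\tau,0]$ converges to the unique positive equilibrium $\bar x$ of \eqref{eq:ode} for which $\bar x+\sum_rk_r\tau_r\bar x^{y_r}y_r\in z(0)+S$.
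\end{theorem}

\begin{proof}
Let $v=\ln x-\ln c$. We use the functional of \cite{LHPS},
\[
\mathcal V(t)=V(x(t))+\sum_rk_r\int_{t-\tau_r}^t\big(x^{y_r}\ln(x^{y_r}/c^{y_r})-x^{y_r}+c^{y_r}\big)\,ds.
\]
With $\alpha_r=y_r\cdot v(t-\tau_r)$ and $\beta_r=y_r'\cdot v(t)$, complex balance gives
\[
\dot{\mathcal V}=-\sum_rk_rc^{y_r}\big(e^{\beta_r}-e^{\alpha_r}-e^{\alpha_r}(\beta_r-\alpha_r)\big)\le0.
\]
So $x$ is bounded as long as it is positive. Then $\dot x_i\ge-Bx_i$, so the solution is positive and global, and
\begin{equation}
x_i(s)\le e^{B(t-s)}x_i(t)\qquad(0\le s\le t).
\label{eq:back}
\end{equation}

Fix $t_0\ge0$, and let $t_n=t_0+n(\bar\tau+1)$ and $t_*=t_m+\bar\tau$. We claim that for each $n\le m$ there are a set $J$ of $n$ species and numbers $\mu_j>0$ such that $\mu_j/C\le x_j\le C\mu_j$ on $[t_n,t_*]$ for $j\in J$, with $C$ independent of $t_0$. Assume this for some $n<m$. Let $I$ be the complement of $J$, and let $s=t_n+\bar\tau$. Let $\mu$ be the largest of the numbers $x_i(s)$, $i\in I$, and $\prod_j\mu_j^{(y_r)_j}$, where $y_r$ is supported in $J$ and $y_r'$ contains a species of $I$. For $i\in I$, we have $x_i\le C\mu$ on $[t_n,s]$ by \eqref{eq:back}, and
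\[
\dot x_i(t)\le C\Big(\mu+\sum_{j\in I}\max_{[t-\bar\tau,t]}x_j\Big)\qquad(s\le t\le t_*).
\]
Gronwall's inequality gives $x_i\le C\mu$ on $[s,t_*]$. Choose $i\in I$ for which the value $\mu$ occurs. Either $x_i(s)=\mu$, or $\dot x_i\ge-Bx_i+\mu/C$ on $[s,t_*]$. In both cases $x_i$ is bounded below by a positive multiple of $\mu$ on $[t_{n+1},t_*]$. This proves the claim.

The case $n=m$ shows that $x_i(t-\tau_r)$ and $x_i(t)$ are comparable for all large $t$. Also $x_i(t)\le z_i(t)\le Cx_i(t)$, by \eqref{eq:back}. Hence $z$ solves \eqref{eq:ode} with variable rates that eventually lie between positive constants. By Theorem \ref{thm:perm}, $z$ is bounded away from the boundary, and so is $x$.

Now $\dot{\mathcal V}$ is integrable and uniformly continuous, so it tends to zero. Thus $\alpha_r-\beta_r\to0$ for every $r$, and by complex balance
\[
\dot x=\sum_rk_rc^{y_r}\big(e^{y_r'\cdot v}y_r'-e^{y_r\cdot v}y_r\big)+o(1)=o(1).
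\]
It follows that $(y_r'-y_r)\cdot v(t)\to0$, and that every limit point of $x$ is a positive equilibrium satisfying the stated constraint. If $\bar x$ and $\tilde x$ both satisfy it, then $\ln\bar x-\ln\tilde x\in S^\perp$ gives
\[
(\bar x-\tilde x)\cdot(\ln\bar x-\ln\tilde x)+\sum_rk_r\tau_r(\bar x^{y_r}-\tilde x^{y_r})(\ln\bar x^{y_r}-\ln\tilde x^{y_r})=0.
\]
Every term is nonnegative, so $\bar x=\tilde x$.
\end{proof}

\end{document}
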